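\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\tX}{\widetilde X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\dv}{\operatorname{div}}

\title{The smoothability of generic normal surface singularities}
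\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{normal surface singularities, smoothing components, generic analytic structure, Gorenstein singularities, integral homology spheres.}
\subjclass[2020]{Primary 32S30, 14B07; Secondary 32S25, 14J17}

\begin{abstract}
We prove that a generic analytic structure on a resolution graph is not smoothable once $-K^2$ exceeds a fixed multiple of the size of the graph. The same holds for generic Gorenstein structures. In particular, there are non--smoothable Gorenstein surface singularities whose link is an integral homology sphere.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The `smoothability problem'.}
An isolated singularity is smoothable if it is the special fibre of a flat deformation with smooth general fibre. This property decides whether the germ has a Milnor fibre, and whether it can occur on a flat limit of smooth varieties.

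Let $(X,o)$ be a complex normal surface singularity. Its topology is encoded by the dual graph $\Gamma$ of the minimal good resolution, and one graph usually supports many analytic structures. We ask which topological types force smoothability, and in particular whether a generic analytic structure on $\Gamma$ can be smoothed.

Rational graphs force it, by Artin \cite{Ar}. In the other direction, Pinkham \cite{Pi} found non--smoothable cones over curves, e.g. the simple elliptic singularities of degree at least $10$. For Gorenstein germs there are obstructions due to Wahl, Steenbrink and Looijenga--Wahl, see \cite{Wa81,LW,Gr}. These compute the invariants of a hypothetical Milnor fibre and show that no lattice has them. Much less is available without the Gorenstein hypothesis, cf. \cite{PP2}.

The case of integral homology sphere links is of special interest. Every such link carries a Gorenstein structure \cite{PP1}. Neumann and Wahl once conjectured that all these structures are complete intersections (see the introduction of \cite{NW}), which would make them smoothable. That conjecture is false \cite{LMN,St1}. Still, we know of no earlier example of a non--smoothable normal surface singularity with such a link, Gorenstein or not.

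\subsection{}
We answer the question about generic structures for all graphs whose canonical cycle is large compared with the graph. Arbitrary genera and cycles in the graph are allowed. Let $E_v$ be the exceptional curves, $g_v$ their genera, and $Z_K$ the anticanonical cycle. Set
$$\kappa:=-Z_K^2,\qquad N:=\sum_v(g_v-E_v^2).$$

\begin{theorem}\label{th:intro}
Let $\Gamma$ be the graph of the minimal good resolution of a normal surface singularity.

(a) If $\kappa\geq 10^6N$, then $\Gamma$ is the graph of a non--smoothable singularity.

(b) If $Z_K$ is integral and $\kappa\geq 1500N$, then $\Gamma$ is the graph of a non--smoothable Gorenstein singularity.

Such a singularity is reached from any resolution with graph $\Gamma$ (in (b): from any Gorenstein one) by finitely many arbitrarily small deformations which preserve the graph.
\end{theorem}

Theorem \ref{th:main} makes precise in which sense the non--smoothable structures are the generic ones.

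\begin{corollary}\label{cor:intro}
Each of the following integral homology spheres is the link of a non--smoothable Gorenstein singularity:

(a) the link of $\{x^p+y^q+z^r=0\}$, for pairwise coprime $p,q,r\geq100$;

(b) the Seifert homology sphere $\Sigma(a_1,\dots,a_n)$, $2\le a_1<\dots<a_n$, $n\geq3$, unless $(a_1,\dots,a_{n-1})$ belongs to a certain finite set;

(c) for each $s$, all but finitely many integral homology sphere links whose graph has $s$ vertices.
\end{corollary}

We have not optimized the constants, and we do not classify the graphs below the bounds. However, in neither part of Theorem \ref{th:intro} can $N$ be replaced by a function of $N$ of sublinear growth, see \ref{ss:sharp}.

\subsection{}
The proof compares the number of moduli with the dimension of the smoothing components. For curves this method goes back to Mumford \cite{Mu}, see also \cite{St2}. For surfaces the dimension is given by a formula of Wahl \cite{Wa81}. We bound it in terms of the geometric genus $p_g$ and the intersection number $\iota$ of two general canonical divisors. The main work is to estimate these two analytic invariants for generic structures.

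For this we reglue the resolution and test the first order variation of functions by Laufer's residue pairing. This is a version of Petri's argument from Brill--Noether theory. Generic analytic structures were studied by Laufer \cite{La73}. For rational homology sphere links, Nagy and N\'emethi computed their geometric genus \cite{NN1}, and they used regluings and residues to study base points \cite{NN2}. Gluings which preserve a two--form appear in \cite{PP1}. Here we use Hamiltonian regluings to show that certain functions on exceptional cycles are first integrals of a foliation. We then count these first integrals by means of the intersection form.

\subsection{}
Section \ref{s:prel} fixes notation and lists the quoted results. Section \ref{s:gen} defines generic structures and states the precise theorems. Section \ref{s:reglue} treats regluings and first integrals. The estimates for $p_g$ and $\iota$ are proved in sections \ref{s:gor} and \ref{s:nongor}, and non--smoothability in section \ref{s:proof}. Section \ref{s:ex} contains examples and the proof of Corollary \ref{cor:intro}.

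\section{Preliminaries}\label{s:prel}

\subsection{The resolution}
Let $\tX\to X$ be the minimal good resolution of a singular normal surface germ. We regard $\tX$ as a germ along $E=\bigcup_{v\in\cV}E_v$. The singular points of $E$ are called nodes. Put $e_v=-E_v^2$ and $s=\#\cV$, and let $\varepsilon$ be the number of nodes. Since $E^2<0$,
\begin{equation}\label{eq:size}
s\le N,\qquad \varepsilon\le N/2.
\end{equation}
The coefficients of a cycle $l$ are denoted by $l_v$, and its support by $|l|$.

\subsection{Topological invariants}
For a rational cycle put $\|l\|^2=-(l,l)$. This is a Euclidean norm, and $\|l\|^2\le N$ for reduced $l$. The cycle $Z_K$ is numerically equivalent to $-K$, where $K=K_{\tX}$. We have
\begin{equation}\label{eq:chi}
\chi(l):=-\tfrac12(l,l-Z_K)=\tfrac12\|l-\tfrac12Z_K\|^2-\tfrac18\kappa .
\end{equation}
Let $Z_K^0$ be the pull--back of the anticanonical cycle of the minimal resolution. Then $Z_K^0\geq0$ and $(Z_K^0,E_v)\le0$ for all $v$. The difference $Z_K^0-Z_K$ is the sum of the total transforms of the curves contracted to reach the minimal resolution. Hence
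\begin{equation}\label{eq:ZK0}
\|Z_K-Z_K^0\|^2\le s,\qquad \|Z_K^0\|^2\le\kappa .
\end{equation}

\begin{lemma}\label{lem:top}
(a) There is an integral cycle $c\geq0$ with $-\chi(c)\geq\kappa/8-N/2$.

(b) If $Z_K$ is integral and non--zero, then $Z_K\geq E$.
\end{lemma}

\begin{proof}
(a) Round the coefficients of $Z_K^0/2$ to neighbouring integers, independently and at random, preserving their expectations. The expectation of $\|c-Z_K^0/2\|^2$ is at most $\sum e_v/4$. So some $c$ has $\|c-Z_K/2\|\le\sqrt N$, by (\ref{eq:ZK0}). Now use (\ref{eq:chi}).

(b) The graph is not of type ADE, so on the minimal resolution all coefficients are positive integers. We reach $\tX$ by blowing up singular points of the reduced exceptional curve. Thus each new coefficient is at least $2-1$.
\end{proof}

Fix $\mathcal W\subset\cV$ and positive integers $b_v$, $v\in\mathcal W$. Put $a_v=-(\sum_{w\in\mathcal W}b_wE_w,E_v)$. For cycles $Y=\sum\psi_vb_vE_v$ and $Y'=\sum\psi'_vb_vE_v$ supported on $\mathcal W$, expansion gives
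\begin{equation}\label{eq:energy}
-(Y,Y')=\sum_{p\in E_v\cap E_w}b_vb_w(\psi_v-\psi_w)(\psi'_v-\psi'_w)+\sum_{v}a_vb_v\psi_v\psi'_v .
\end{equation}
The first sum has one term for each node joining two vertices of $\mathcal W$.

\subsection{Some analytic invariants. Differential forms.}\label{ss:forms}
Put $\Omega=H^0(\tX\setminus E,\Omega^2_{\tX})$; its elements are called forms. We use the following facts from \cite{La72}, valid on any resolution. One has $H^1(K+L)=0$ for every nef line bundle $L$, and for cycles $l\geq0$
\begin{equation}\label{eq:dual}
H^0(K+l)/H^0(K)=H^0(\omega_l)=H^1(\cO_l)^*,\qquad \dim\Omega/H^0(K)=p_g .
\end{equation}
Fix a cycle $L_0>0$ with $-L_0-K$ nef. For every analytic structure we then have $p_g=h^1(\cO_{L_0})$ and $\Omega=H^0(K+L_0)$. Lemma \ref{lem:top}(a) gives
\begin{equation}\label{eq:pglow}
p_g\geq \kappa/8-N/2.
\end{equation}

After a sequence of blow ups $\tX'\to\tX$, the forms generate an invertible sheaf $M$. Let $M^2$ be the square of the rational cycle numerically equivalent to $M$, and set
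$$\iota=\iota(X):=-M^2 .$$
This does not depend on $\tX'$. It lies in $\frac1\Delta\Z_{\geq0}$, where $\Delta=\det(-(E_v,E_w))$. It vanishes if $X$ is Gorenstein.

Let $\eta_1,\eta_2$ be forms whose zero divisors on $X$ have no common component. Write $\eta_1\cdot\eta_2$ for Mumford's rational intersection number of these divisors at $o$. Regard the $\eta_i$ as meromorphic sections of a line bundle $L=K+(\mbox{exceptional cycle})$ on some resolution. Let their divisors be $D_i+R_i$, with $R_i$ exceptional and $D_i$ without exceptional components. The definition of Mumford's pull--back gives
\begin{equation}\label{eq:mumford}
\eta_1\cdot\eta_2=D_1\cdot(D_2+R_2)+R_1\cdot L-L^2 .
\end{equation}
If $L=M$, then $R_i\geq0$ and $L$ is nef. Therefore
\begin{equation}\label{eq:iota}
\eta_1\cdot\eta_2\geq\iota(X).
\end{equation}

\subsection{Deformations}\label{ss:def}
Put $S=\Theta_{\tX}(-\log E)$. By a \emph{family} we mean a deformation $\{\tX_t\}$ of $\tX$ over a reduced germ $(T,0)$, together with a lifting of each $E_v$. Its Kodaira--Spencer map takes values in $H^1(S)$. Contracting the exceptional curve of $\tX_t$ gives a singularity $X_t$ with graph $\Gamma$. Let $\Def(X)$ be the base of the semi--universal deformation of $X$. We use the following known results.

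\smallskip
(D1) If $p_g(X_t)$ is constant, the family blows down to a flat deformation of $X$ with fibres $X_t$ \cite{Ri1,Ri2}.

(D2) $H^1_E(S)=0$, hence $H^1(S)\to H^1(\tX\setminus E,\Theta)$ is injective (\cite{Wa75}, see also \cite[\S2]{Wa15}).

(D3) Versality is an open condition \cite{Fl}.

(D4) Every one--parameter smoothing of $X$ is the germ at $o$ of a flat projective family $\{V_t\}$ over a disc which is smooth away from $o$ \cite[Appendix]{Lo}.

(D5) A smoothing with Milnor fibre $\mathcal F$ lies on a component of $\Def(X)$ of dimension
$$h^1(\Theta_{\tX})-14p_g+2\big(\chi_{top}(\mathcal F)-\chi_{top}(E)\big).$$
This is \cite[Theorem 3.13]{Wa81}, completed by \cite{GL,GS,Lo}. In this form it follows by eliminating $\alpha$ from the two formulae of \cite[Theorem 1.1]{Wa15}. Moreover, $h^1(\Theta_{\tX})=h^1(S)+N-s$, see \cite[\S2]{Wa15}.

\section{Generic analytic structures}\label{s:gen}

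\subsection{The working definition}\label{ss:generic}
Only finitely many invariants have to be generic. Consider the cycles $0<l\le L_0$ on $\tX$. For the blow up $\pi$ of each node, with exceptional curve $F$, consider also those cycles $\pi^*l-2F$ which are effective. Let $\fh(\tX)$ be the sum of the numbers $h^1(\cO)$ over this finite list of cycles. Each summand is upper semicontinuous in families.

\begin{definition}
The resolution $\tX$ is \emph{generic} if in every family through $\tX$ one has
$$(\fh(\tX_t),\iota(X_t))\geq(\fh(\tX),\iota(X))$$
in the lexicographic order, for all $t$ near $0$. It is \emph{Gorenstein generic} if $X$ is Gorenstein and $\fh$ is constant near $0$ in every family through $\tX$ in which all $X_t$ are Gorenstein.
\end{definition}

In both cases $h^0(\cO)$ and $h^1(\cO)$ of each listed cycle are constant in the families in question. In particular, so is $p_g$. The pair $(\fh,\iota)$ takes values in a well--ordered set. Hence finitely many arbitrarily small deformations make any structure generic, and any Gorenstein structure Gorenstein generic.

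\subsection{The new results}

\begin{theorem}\label{th:est}
(a) If $\tX$ is Gorenstein generic, then
$$p_g\le\frac\kappa8+\sqrt{(\varepsilon+4s)\kappa}+\varepsilon+s+1 .$$

(b) If $\tX$ is generic and $p_g>0$, then
$$p_g\le\frac\kappa8+s,\qquad \sqrt\iota\le\frac{\sqrt\kappa}2+\big(7\sqrt{N\kappa}+23N\big)^{1/2}.$$
\end{theorem}

Let $T_0$ be the smooth base of a family through $\tX$ whose Kodaira--Spencer map is an isomorphism onto $H^1(S)$. Such a family is constructed in \ref{ss:reglue}.

\begin{theorem}\label{th:main}
(a) Let $\tX$ be generic and $\kappa\geq10^6N$. Then $X_t$ is not smoothable for $t$ outside a proper analytic subgerm of $T_0$.

(b) Let $\tX$ be Gorenstein generic and $\kappa\geq1500N$. Then there is a subgerm $T\subset T_0$, of codimension at most $p_g$, along which $X_t$ is Gorenstein. Moreover, $X_t$ is not smoothable for $t$ outside a nowhere dense analytic subgerm of $T$.
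\end{theorem}

A graph with integral $Z_K$ carries a Gorenstein structure by \cite{PP1}. Thus Theorem \ref{th:main} and \ref{ss:generic} imply Theorem \ref{th:intro}.

\section{Regluings and first integrals}\label{s:reglue}

\subsection{Regluings}\label{ss:reglue}
Fix a smooth point $q\in E_v$ of $E$, and coordinates $(x,y)$ at $q$ with $E=\{x=0\}$. Let
$$\xi=\alpha\,x\partial_x+\beta\,\partial_y,\qquad \alpha,\beta\in\C\{x,y\}[y^{-1}].$$
Cover $\tX$ by a neighbourhood $U_1$ of a small disc around $q$ in $E_v$ and a neighbourhood $U_0$ of the complement in $E$ of a smaller disc. Glue them again by the time $t$ flow of $\xi$. For small $t$ this flow is defined near the overlap and preserves $\{x=0\}$. We get a family, the \emph{regluing} by $\xi$. Its Kodaira--Spencer class is the \v Cech class of $\xi$.

These classes span $H^1(S)$. Indeed, let $H$ consist of one curve $\{y=0\}$ for each $v$. Then $H^1(S(nH))=0$ for $n\gg0$, so $H^0(S(nH)/S)\to H^1(S)$ is onto. Composing the flows of fields whose classes form a basis, we obtain $T_0$.

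The rest of this subsection applies also to blow ups of $\tX$. We write $\Res$ for the coefficient of $x^{-1}y^{-1}dx\wedge dy$.

\begin{lemma}\label{lem:petri}
Let $P,Q\geq0$ be cycles without common components, and $v\in|P|$. Assume that $h^0(\cO_P(Q))$ is constant in the regluing by $\xi$. Then
$$\Res(\xi(f)\,\eta)=0\qquad\mbox{for all } f\in H^0(\cO_P(Q)),\ \eta\in H^0(K+P-Q).$$
\end{lemma}

\begin{proof}
By Grauert's base change theorem $f$ extends to the family. Differentiating the gluing condition at $t=0$ gives $\xi(f)=u_0-u_1$, with $u_i$ a section of $\cO_P(Q)$ on $U_i$. Hence $\xi(f)\eta$ is a coboundary in $\omega_P$. Its residue vanishes by the residue theorem on $P$.
\end{proof}

If the flow of $\xi$ preserves a form $\eta_0$, then $\eta_0$ defines a form on every $\tX_t$, with the same divisor.

\begin{lemma}\label{lem:ham}
Let $P,Q,v$ be as above. Let $\eta_0$ be a form which equals $u\,x^{-n}dx\wedge dy$ at $q$, with $u$ a unit and $n\geq1$. Assume that $h^0(\cO_P(Q))$ is constant in all regluings at $q$ which preserve $\eta_0$. Let $\phi\eta_0\in H^0(K+P-Q)$, where $\phi=x^b$ at $q$ and $0<b<n$. Then every $f\in H^0(\cO_P(Q))$ is independent of $y$ modulo $x^{n-b}$.
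\end{lemma}

\begin{proof}
Take $h=x^{-j}y^{-i}$ with $0\le j<n$ and $i\geq1$, and put $\xi=u^{-1}x^n(h_y\partial_x-h_x\partial_y)$. This field has the required shape. Its contraction with $\eta_0$ is $dh$, so it preserves $\eta_0$. Exact forms have no residue, hence
$$0=\Res(\xi(f)\phi\eta_0)=\Res(\phi\,df\wedge dh)=\pm\Res(h\,df\wedge d\phi).$$
As $i$ and $j$ vary, this says that $x^{b-1}f_y$ is divisible by $x^{n-1}$.
\end{proof}

\subsection{First integrals}\label{ss:first}
Let $l>0$ be a cycle. Let $\phi$ be a meromorphic function with order $b_v>0$ along each $E_v$, $v\in|l|$. On each of these curves fix a general point, and coordinates there with $\phi=x^{b_v}$. A rational function $f$ on $l$ is a \emph{first integral} (with respect to $\phi$) if at these points
$$f\equiv\sum_{0\le j<l_v}c_{v,j}(f)\,x^j \pmod{x^{l_v}},\qquad c_{v,j}(f)\in\C .$$
Let $\ord_vf$ be the least $j$ with $c_{v,j}(f)\neq0$, and $\infty$ if there is none. For $f\neq0$ put
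$$\rho(f)=\min_v\frac{\ord_vf}{b_v},\qquad W(f)=\{v\in|l|:\ \ord_vf=\rho(f)b_v\}.$$
The initial form $\ini_vf$ is a rational section of $\cO_{E_v}(-(\ord_vf)E_v)$, and $\ini_v\phi$ is defined likewise. The function $f^{b_v}/\phi^{\ord_vf}$ is constant on $E_v$. Therefore
\begin{equation}\label{eq:prop}
\rho(f)b_v\in\Z\quad\mbox{and}\quad \dv(\ini_vf)=\rho(f)\dv(\ini_v\phi)\qquad(v\in W(f)).
\end{equation}

\begin{lemma}\label{lem:count}
Let $A$ be a vector space of first integrals, and let $\Lambda_v\subset\Q$ be finite sets. Assume that every non--zero $f\in A$ has some $v\in W(f)$ with $\rho(f)\in\Lambda_v$. Then $\dim A\le\sum_v\#\Lambda_v$.
\end{lemma}

\begin{proof}
Take those linear functionals $c_{v,\rho b_v}$, $\rho\in\Lambda_v$, which are defined. Their common kernel in $A$ is zero.
\end{proof}

\begin{lemma}\label{lem:edge}
Let $v\in W(f)$, $\rho=\rho(f)$, and let $p\in E_v\cap E_w$ be a node. Assume that $f$ is regular at $p$, and that $\phi=(\mbox{unit})\cdot x^{b_v}y^{b_w}$ there, with $E_v=\{x=0\}$, $E_w=\{y=0\}$, $b_w>0$. Then $\rho b_w\in\Z$. If moreover $\rho b_w<l_w$, then $w\in W(f)$.
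\end{lemma}

\begin{proof}
By (\ref{eq:prop}), a local lift of $f$ contains the monomial $x^{\rho b_v}y^{\rho b_w}$. If $\rho b_w<l_w$, this gives $\ord_wf\le\rho b_w$.
\end{proof}

Finally, $\gcd(m,n)\le\sqrt{mn}$ for positive integers $m,n$. So for an interval $I$ of length $\lambda$,
\begin{equation}\label{eq:gcd}
\#\{\rho\in I:\ \rho m\in\Z,\ \rho n\in\Z\}\le\sqrt{mn}\,\lambda+1 .
\end{equation}

\section{Proof of Theorem \ref{th:est}{\it (a)}}\label{s:gor}

\subsection{Reduction to first integrals}
We may assume $Z_K\neq0$. Then $Z_K=\sum z_vE_v\geq E$ by Lemma \ref{lem:top}(b). Let $\eta_0$ be a form with divisor $-Z_K$. Let $\phi$ be a general element of the maximal ideal $\mathfrak m$, with divisor $\sum b_vE_v+D$. Here $b_v>0$ for all $v$, and $D\neq0$. Put
$$a_v=D\cdot E_v,\qquad \theta_v=z_v/b_v,\qquad l_v=\max(z_v-b_v,0).$$
Since $\mathfrak m\eta_0\subset H^0(K+l)$, (\ref{eq:dual}) and (\ref{eq:chi}) give
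\begin{equation}\label{eq:pgA}
p_g\le1+h^1(\cO_l)\le1+\kappa/8+h^0(\cO_l).
\end{equation}
A regluing which preserves $\eta_0$ has Gorenstein fibres, so it preserves $h^0(\cO_l)$. By Lemma \ref{lem:ham}, with $P=l$ and $Q=0$, all elements of $H^0(\cO_l)$ are first integrals.

For a node $p\in E_v\cap E_w$ put $\cE_p=b_vb_w(\theta_v-\theta_w)^2$. For a vertex put $\cE_v=a_vb_v\theta_v^2$. By (\ref{eq:energy}),
\begin{equation}\label{eq:kappa}
\kappa=\sum_p\cE_p+\sum_v\cE_v .
\end{equation}

\subsection{The possible values of $\rho$}
For each $v$ with $a_v>0$ fix a point $p_v\in D\cap E_v$. Let $0\ne f\in H^0(\cO_l)$, $\rho=\rho(f)$ and $W=W(f)$. For $v\in W$ we have $0\le\rho<\theta_v-1$.

\smallskip
{\bf Case 1: $a_v=0$ for all $v\in W$.} Then $W\neq\cV$, so there is a node $p\in E_v\cap E_w$ with $v\in W$ and $w\notin W$. Lemma \ref{lem:edge} gives $\rho b_w\in\Z$ and $\theta_w-1\le\rho<\theta_v-1$. By (\ref{eq:gcd}) this leaves at most $\sqrt{\cE_p}+1$ values for the pair $(v,p)$. It leaves none unless $\theta_v>\theta_w$.

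\smallskip
In the remaining cases take $v\in W$ with $a_v>0$. Let $a\le a_v$ be the intersection multiplicity of $D$ and $E_v$ at $p_v$.

\smallskip
{\bf Case 2: $p_v$ is a smooth point of $E$.} Then $\rho a\in\Z$ by (\ref{eq:prop}). This leaves at most $\sqrt{ab_v}(\theta_v-1)+1\le\sqrt{\cE_v}$ values.

\smallskip
Now let $p_v\in E_v\cap E_w$, and put $\beta=b_w+a$. This is the order of $\ini_v\phi$ at $p_v$, so $\rho\beta\in\Z$.

\smallskip
{\bf Case 3: $(\rho+1)\beta\geq z_w$.} Then $\rho$ lies in an interval of length
$$\theta_v-z_w/\beta=\big(b_w(\theta_v-\theta_w)+a\theta_v\big)/\beta .$$
Since $a,b_w\le\beta$, (\ref{eq:gcd}) leaves at most $\sqrt{b_vb_w}\max(\theta_v-\theta_w,0)+\sqrt{\cE_v}+1$ values.

\smallskip
{\bf Case 4: $(\rho+1)\beta<z_w$.} Take coordinates at $p_v$ with $E_v=\{x=0\}$ and $E_w=\{y=0\}$. The Newton polygon of $\phi$ begins at $(b_v,\beta)$. Let $\beta'$ be the $y$--exponent of its next vertex, so that $b_w\le\beta'<\beta$. We claim that $\rho\beta'\in\Z$. We may assume $\rho>0$.

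Let $G$ be a local lift of $f$, and put $J=xy(G_x\phi_y-G_y\phi_x)$. This is the coefficient of the logarithmic form $dG\wedge d\phi$. Modulo $x^{z_v}$ that form does not depend on the lift, so it is defined along all of $E_v$. It vanishes near the point chosen in \ref{ss:first}, hence $x^{z_v}$ divides $J$. In the same way $y^{z_w}$ divides $J$ if $l_w>0$. If $l_w=0$ this is automatic, because then $b_w\geq z_w$.

Give $x,y$ the weights $1,\lambda$. For small $\lambda>0$ the initial forms of $G$ and $\phi$ are multiples of $x^{\rho b_v}y^{\rho\beta}$ and $x^{b_v}y^\beta$. Take the least $\lambda$ for which one of the two initial forms $G_0,\phi_0$ is not a monomial. They still contain these monomials, so the sum of their weighted degrees is
$$(\rho+1)(b_v+\lambda\beta)<z_v+\lambda z_w .$$
Hence their Jacobian vanishes. By Euler's relation $G_0$ is a constant multiple of $\phi_0^{\,\rho}$. In particular $\phi_0$ is not a monomial, and its lowest $y$--exponent is $\beta'$. The lowest $y$--exponent of $G_0$ is then $\rho\beta'$, which proves the claim.

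Thus $\rho(\beta-\beta')\in\Z$, where $0<\beta-\beta'\le a$, and $\beta-\beta'$ does not depend on $f$. As in Case 2, at most $\sqrt{\cE_v}$ values remain.

\subsection{The count}
A node contributes in Case 1 or Case 3 only through the vertex with larger $\theta$. It cannot contribute in both, since that vertex has $a_v=0$ in Case 1 and $a_v>0$ in Case 3. Lemma \ref{lem:count}, the Cauchy--Schwarz inequality and (\ref{eq:kappa}) give
$$h^0(\cO_l)\le\sum_p\sqrt{\cE_p}+2\sum_v\sqrt{\cE_v}+\varepsilon+s\le\sqrt{(\varepsilon+4s)\kappa}+\varepsilon+s .$$
Together with (\ref{eq:pgA}) this proves Theorem \ref{th:est}(a). \qed

\section{Proof of Theorem \ref{th:est}{\it (b)}}\label{s:nongor}

In this section $\tX$ is generic and $p_g>0$.

\subsection{Polar cycles}
A cycle is \emph{polar} if it is the divisor of poles of a form. Polar cycles are $\le L_0$. For rational homology sphere links, part (a) below is contained in \cite{NN1}. The blow up in part (b) is used as in \cite{NN2}.

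\begin{lemma}\label{lem:polar}
Let $l>0$ be polar.

(a) Every element of $H^0(\cO_l)$ is locally constant.

(b) If $p\in E_v\cap E_w$, $l_v\geq2$ and $l_w\geq1$, then $p$ is not a base point of $K+l$.
\end{lemma}

\begin{proof}
(a) Let $\eta$ have polar divisor $l$, and let $f\in H^0(\cO_l)$. At a general point of $E_v$, $v\in|l|$, apply Lemma \ref{lem:petri} to the fields $x^{j+1}y^{-i}\partial_x$ and $x^jy^{-i}\partial_y$, where $j\geq0$, $i\geq1$. It shows that $xf_x\eta$ and $f_y\eta$ have no pole. So $f$ is constant modulo $x^{l_v}$ there. The restriction of $f$ to the reduced curve is locally constant, and $\cO_l$ has no embedded points. This proves (a).

(b) Blow up $p$ and put $l'=\pi^*l-2F$. Its $F$--coefficient is $k=l_v+l_w-2\geq1$, and $\chi(l')=\chi(l)+1$. If $p$ is a base point, then $h^1(\cO_{l'})=h^1(\cO_l)$ by (\ref{eq:dual}). Hence $h^0(\cO_{l'})=h^0(\cO_l)+1$.

The cycle $l'$ is listed in \ref{ss:generic}, so the argument of (a) applies along all its components other than $F$. Thus every $f\in H^0(\cO_{l'})$ is the sum of a locally constant function and a section of $\cO_{kF}(kF-l')$. The last sheaf is filtered by line bundles on $F$ of degrees $i-l_v-l_w<0$, $0\le i<k$. So $f$ is locally constant. Since $|l|$ and $|l'|$ have equally many connected components, we get a contradiction.
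\end{proof}

For $c\geq0$ let $c^\circ\le c$ be the polar cycle of a general element of $H^0(K+c)$. By (\ref{eq:dual}) and the lemma,
\begin{equation}\label{eq:circ}
-\chi(c)\le h^1(\cO_c)=h^1(\cO_{c^\circ})\le s-\chi(c^\circ).
\end{equation}
Put $Z=L_0^\circ$. Then $p_g\le s-\chi(Z)\le s+\kappa/8$, which is the first inequality of Theorem \ref{th:est}(b).

Let $E_Z$ be the reduced cycle with support $|Z|$. For the rest of the section put
$$l=(Z-E_Z)^\circ,\qquad b=Z-l .$$
From (\ref{eq:chi}), (\ref{eq:pglow}) and (\ref{eq:circ}) we obtain
\begin{equation}\label{eq:near}
\|Z-\tfrac12Z_K\|^2\le3N,\qquad \|l-\tfrac12Z_K\|^2\le(\sqrt3+1)^2N+2s\le(3.1)^2N,\qquad\|b\|\le5\sqrt N .
\end{equation}
Since $0\le b^\circ\le b$ and $-Z_K^0$ is nef, (\ref{eq:ZK0}) gives
$$-2\chi(b^\circ)\le-(b,Z_K^0)+\sqrt s\,\|b^\circ\|-\|b^\circ\|^2\le5\sqrt{N\kappa}+s/4 .$$
Consequently
\begin{equation}\label{eq:hb}
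h^1(\cO_b)\le\tfrac52\sqrt{N\kappa}+\tfrac98N .
\end{equation}

\subsection{A space which controls $\iota$}\label{ss:A}
Let $\pi:\tX'\to\tX$ and $M$ be as in \ref{ss:forms}. Write $K'$ for the canonical divisor of $\tX'$ and $E'$ for its exceptional curve. Then $M=K'+P-Q$, where $P,Q\geq0$ have no common component. We have $P_v=Z_v$ for $v\in\cV$.

Let $\eta_0$ be a general form. By Bertini's theorem its divisor as a section of $M$ is a disjoint union $D=\bigcup D_j$ of discs, which meet $E'$ transversally at smooth points. Put
$$A=H^0(\cO_P(Q)).$$
Every form is a section of $M$, and $M|_P=\omega_P(-Q)$. By (\ref{eq:dual}),
\begin{equation}\label{eq:full}
H^0(\omega_P(-Q))=H^0(\omega_P)=\Omega/H^0(K').
\end{equation}
Serre duality on $P$ now gives
\begin{equation}\label{eq:dimA}
\dim A=p_g+\chi(P)+(P,Q).
\end{equation}

\begin{lemma}\label{lem:iotaA}
$\sqrt\iota\le\sqrt\kappa/2+\sqrt{2\dim A+N}$.
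\end{lemma}

\begin{proof}
We first show that $\chi(-Q)=0$. The map $H^1(M-P)\to H^1(M)$ is injective by (\ref{eq:full}). It is also zero. Indeed, multiplication by $\eta_0$ maps $H^1(\cO(-P))$ onto $H^1(M-P)$, since $D$ is Stein. Moreover $H^1(\cO(-P))\to H^1(\cO)$ vanishes, since $h^1(\cO_P)=p_g$. Thus $H^1(K'-Q)=0$. We also have $H^0(K'-Q)=H^0(K')$ and $H^1(K')=0$. So $K'|_Q$ has no cohomology, and its Euler characteristic is $\chi(-Q)$.

By (\ref{eq:dimA}) it follows that $\chi(P-Q)=\dim A-p_g$. Let $F_i$ be the total transforms of the curves created by $\pi$. Write $M=\pi^*(K+Z^*)-\sum m_iF_i$, with $Z^*$ a cycle on $\tX$. Here $m_i=M\cdot F_i\geq0$. Then
$$\chi(P-Q)=\chi(Z^*)+\sum\frac{m_i(m_i+1)}2,\qquad\iota=\|Z_K-Z^*\|^2+\sum m_i^2 .$$
By (\ref{eq:chi}) and (\ref{eq:pglow}) we get $\|Z^*-Z_K/2\|^2+\sum m_i^2\le2\dim A+N$. The lemma follows from the triangle inequality.
\end{proof}

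\subsection{The behaviour of $A$ under regluing}
Let $q$ be a general point of $E_v$, $v\in|Z|$. A regluing at $q$ deforms $\tX$ and $\tX'$ simultaneously.

\begin{lemma}\label{lem:const}
The dimension of $A$ is constant in every regluing at $q$ which preserves $\eta_0$.
\end{lemma}

\begin{proof}
On $\tX'_t$ put $M_t=K'+P-Q$. The form $\eta_0$ is a section of $M_t$ with divisor $D$. It suffices to show that for small $t$ every form on $X_t$ is a section of $M_t$. Indeed, (\ref{eq:full}) and (\ref{eq:dimA}) then hold on $\tX_t'$, and $p_g$ is constant.

For a form $\eta$ on $X_t$, regarded as a meromorphic section of $M_t$, let $o_j(\eta)$ be the order of $\eta|_{D_j}$ at $D_j\cap E'$. For $t=0$ the bundle $M$ is globally generated, so some form has $o_j=0$ for all $j$. By (D1) the family blows down to a flat family of Cohen--Macaulay surfaces. The relative dualizing sheaf commutes with base change, so this form extends holomorphically in $t$. Its Laurent coefficients of order zero on the discs $D_j$ remain non--zero. Hence, for small $t$, a general form $\eta$ on $X_t$ has $o_j(\eta)\le0$ for all $j$.

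Write its divisor as $D_\eta+R_+-R_-$, where $R_\pm\geq0$ are exceptional cycles without common components, and $D_\eta$ has no exceptional component. Suppose that $R_-\neq0$.

Assume first that $o_j(\eta)=0$ for all $j$. Then $D_\eta$ passes through every point of $D$ which lies on $R_-$. So each component $C$ of $R_-$ satisfies $D_\eta\cdot C\geq D\cdot C=M_t\cdot C$. This gives $R_-\cdot C\geq R_+\cdot C\geq0$, hence $R_-^2\geq0$, which is impossible.

Therefore $\sum o_j(\eta)<0$. By (\ref{eq:iota}) and (\ref{eq:mumford}),
$$\iota(X_t)\le\eta_0\cdot\eta=\sum_jo_j(\eta)-M_t^2<\iota(X).$$
Since $\fh$ is constant, this contradicts the genericity of $\tX$. So $R_-=0$ for a general form, and hence for every form.
\end{proof}

\subsection{The dimension of $A$}
Lemma \ref{lem:iotaA} and the next statement complete the proof of Theorem \ref{th:est}(b).

\begin{proposition}
$\dim A\le\frac72\sqrt{N\kappa}+11N$.
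\end{proposition}

\begin{proof}
{\bf Step 1: first integrals.} Multiplication by $\eta_0$ embeds $A$ into $H^0(\omega_P)=\Omega/H^0(K)$. So each $f\in A$ is represented by a meromorphic function $\eta/\eta_0$ on $\tX$, with $\eta\in\Omega=H^0(K+Z)$. Let $\bar A$ be the space of restrictions of these functions to $l$. If $f$ restricts to zero, then $\eta\in H^0(K+b)$. Thus
\begin{equation}\label{eq:AAbar}
\dim A\le h^1(\cO_b)+\dim\bar A .
\end{equation}
We may assume $l>0$. Let $\eta_1\in H^0(K+l)$ be general, and put $\phi=\eta_1/\eta_0$. For $v\in|l|$ its order along $E_v$ is $b_v=Z_v-l_v\geq1$. By Lemmas \ref{lem:const} and \ref{lem:ham}, $\bar A$ consists of first integrals.

\smallskip
{\bf Step 2: good and bad vertices.} Call $v\in|l|$ \emph{good} if $l_v\geq2$ and $\ini_v\phi$ has no pole, and \emph{bad} otherwise. Put $d_v=(K+Z)\cdot E_v$. This is the number of zeros on $E_v$ of the section $\eta_0$ of $K+Z$. So the poles of $\ini_vf$ have order at most $d_v$.

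Let $v\in W(f)$ be bad. If $l_v=1$, then $\rho(f)=0$. Otherwise apply (\ref{eq:prop}) at a fixed pole of $\ini_v\phi$. In both cases at most $d_v+1$ values of $\rho(f)$ are possible. With $E_l$ the reduced cycle on $|l|$, (\ref{eq:near}) and adjunction give
\begin{equation}\label{eq:dv}
\sum_{v\in|l|}(d_v+1)\le(Z-\tfrac12Z_K,E_l)+\tfrac12K\cdot E_l+s\le(\sqrt3+2)N .
\end{equation}

Let $v$ be good, and let $p$ be a node joining it to $w\in|l|$. By Lemma \ref{lem:polar}(b), $\eta_0$ generates $K+Z$ and $\eta_1$ generates $K+l$ at $p$. So all $f\in\bar A$ are regular at $p$, and $\phi=(\mbox{unit})\cdot x^{b_v}y^{b_w}$. Define $a_v$ as in (\ref{eq:energy}), with $\mathcal W=|l|$. For good $v$ it counts the zeros of $\ini_v\phi$ away from these nodes. In particular $a_v\geq0$, and $\rho(f)a_v\in\Z$ if $v\in W(f)$.

\smallskip
{\bf Step 3: an auxiliary cycle.} Put $\zeta_v=l_v/b_v$, and let $\Gamma_\rho$ be the full subgraph on $\{v\in|l|:\zeta_v>\rho\}$. Let $I_v$ be the set of $\rho\in[0,\zeta_v)$ such that the component of $v$ in $\Gamma_\rho$ has only good vertices. This is an interval, empty for bad $v$. Denote its length by $\psi_v\le\zeta_v$.

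If $v,w$ are adjacent and $\zeta_w\le\zeta_v$, then $I_w=I_v\cap[0,\zeta_w)$. Hence $0\le\psi_v-\psi_w\le\zeta_v-\zeta_w$. Put $Y=\sum\psi_vb_vE_v$. Termwise comparison in (\ref{eq:energy}) gives $\|Y\|^2\le-(Y,l)$. Therefore
\begin{equation}\label{eq:Y}
\|Y\|\le\|l\|\le\tfrac12\sqrt\kappa+3.1\sqrt N .
\end{equation}

\smallskip
{\bf Step 4: the count.} Suppose that $W(f)$ has only good vertices, and put $\rho=\rho(f)$. By Lemma \ref{lem:edge}, $W(f)$ is a union of components of $\Gamma_\rho$. So $\rho\in I_v$ for all $v\in W(f)$.

If some $v\in W(f)$ has $a_v>0$, then (\ref{eq:gcd}) leaves at most $\sqrt{a_vb_v}\,\psi_v+1$ values for this $v$. Otherwise some node joins a vertex $v\in W(f)$ to a vertex $w\in|l|\setminus W(f)$, since $\sum_{v\in W(f)}b_vE_v$ has non--zero square. Then $\rho b_w\in\Z$ and $\rho\in I_v\setminus I_w$. This leaves at most $\sqrt{b_vb_w}(\psi_v-\psi_w)+1$ values for this node.

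By Lemma \ref{lem:count}, the Cauchy--Schwarz inequality, (\ref{eq:energy}) and (\ref{eq:dv}),
$$\dim\bar A\le\sqrt{\varepsilon+s}\,\|Y\|+\varepsilon+s+(\sqrt3+2)N .$$
By (\ref{eq:size}) and (\ref{eq:Y}) this is at most $\sqrt{N\kappa}+9.5N$. Now use (\ref{eq:AAbar}) and (\ref{eq:hb}).
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:proof}

\subsection{The dimension of smoothing components}
The statements of this subsection hold for every analytic structure.

\begin{proposition}\label{prop:dim}
Every smoothing component of $\Def(X)$ has dimension at most
$$h^1(S)+N-s+10p_g+2\iota-2\kappa .$$
\end{proposition}

\begin{proof}
Take a smoothing on the component and globalize it by (D4). Let $\widetilde V$ and $V'$ be the resolutions of $V_0$ given by $\tX$ and $\tX'$. We have
$$\chi(\cO_{V_t})=\chi(\cO_{\widetilde V})+p_g,\qquad c_2(V_t)-c_2(\widetilde V)=\chi_{top}(\mathcal F)-\chi_{top}(E).$$
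By Noether's formula and (D5), the dimension equals
$$h^1(S)+N-s+10p_g-2(K_{V_t}^2-K_{\widetilde V}^2).$$
Let $\bar M$ be the line bundle on $V'$ generated by $\omega_{V_0}$. With Mumford's intersection theory on $V_0$ we have $\bar M^2=K_{V_0}^2-\iota=K_{\widetilde V}^2+\kappa-\iota$. It remains to prove $K_{V_t}^2\geq\bar M^2$.

Choose a relatively very ample $H$ such that the relative dualizing sheaf, twisted by $H$, is globally generated. Its sections induce a base point free subsystem of $|\bar M+H|$. So two general sections have $(\bar M+H)^2$ isolated common zeros on $V_0\setminus\{o\}$, counted with multiplicity. These zeros persist on $V_t$ for small $t$, and also under small changes of the sections. As $K_{V_t}+H$ is globally generated, we get $(K_{V_t}+H)^2\geq(\bar M+H)^2$. Finally, $K_{V_t}\cdot H=\bar M\cdot H$, because a general member of $|H|$ avoids $o$.
\end{proof}

\begin{proposition}\label{prop:crit}
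Let $T\subset T_0$ be a reduced subgerm along which $p_g$ is constant, and whose components have codimension at most $r$. Assume that
\begin{equation}\label{eq:crit}
10p_g+2\iota+r+N-s\le2\kappa .
\end{equation}
Then $X_t$ is not smoothable for $t$ outside a nowhere dense analytic subgerm of $T$.
\end{proposition}

\begin{proof}
By (D1) there is a classifying map $T\to\Def(X)$. A Zariski tangent vector in its kernel induces the trivial deformation of $\tX\setminus E$, so it is zero by (D2). Thus $T$ embeds into $\Def(X)$.

The fibre over $t\in T$ has exactly one singular point, because the curves $E_v$ already span the second homology of $\tX_t$. If this point is smoothable, then by (D3) $t$ lies on a smoothing component.

By Proposition \ref{prop:dim} and (\ref{eq:crit}), each component of $T$ has at least the dimension of each smoothing component. If it were contained in one of them, the two would coincide. This is impossible, since all fibres over $T$ are singular.
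\end{proof}

\subsection{The generic case}
Take $T=T_0$ and $r=0$. By (\ref{eq:pglow}) we have $p_g>0$. For $\kappa\geq10^6N$, Theorem \ref{th:est}(b) gives $\iota\le(0.584)^2\kappa<0.342\kappa$. So the left side of (\ref{eq:crit}) is at most
$$1.25\kappa+0.684\kappa+10N<2\kappa .$$
This proves Theorem \ref{th:main}(a).

\subsection{The Gorenstein case}
The cycles $Z_K$ form a flat family of compact curves over $T_0$. The cohomology of its relative dualizing sheaf is computed, compatibly with base change, by a map of free modules $B(t)$ with $B(0)=0$. Its target has rank $h^1(\omega_{Z_K})=h^1(\cO_{Z_K})=p_g$.

Let $\sigma\in\ker B(0)$ correspond to a nowhere vanishing section of $\omega_{Z_K}$. Let $T$ be the reduced germ $\{B(t)\sigma=0\}$. It is defined by $p_g$ equations. Over $T$, the vector $\sigma$ gives a section of the relative dualizing sheaf, and this section has no zeros for small $t$. By (\ref{eq:dual}) it lifts to a form on $\tX_t$ with divisor $-Z_K$. So $X_t$ is Gorenstein for $t\in T$, and $p_g$ is constant along $T$ by genericity.

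Now take $r=p_g$ and $\iota=0$. By Theorem \ref{th:est}(a) and (\ref{eq:size}),
$$11p_g+N-s\le\tfrac{11}8\kappa+11\sqrt{4.5N\kappa}+27.5N .$$
For $\kappa\geq1500N$ this is at most $(1.375+0.603+0.019)\kappa<2\kappa$. Proposition \ref{prop:crit} gives Theorem \ref{th:main}(b). \qed

\section{Examples}\label{s:ex}

For an integral homology sphere link one has $\Delta=1$, so $Z_K$ is integral. To prove Corollary \ref{cor:intro} we only have to check that $\kappa\geq1500N$.

\subsection{Seifert homology spheres}
Consider the star--shaped graph of $\Sigma(a_1,\dots,a_n)$, with central curve $E_0$. Put $a=\prod a_i$ and $\gamma=n-2-\sum1/a_i$, and assume $\gamma>0$. Let $E_0^*$ be the cycle with $(E_0^*,E_v)=-\delta_{0v}$. Solving the linear equations along the legs shows that $\|E_0^*\|^2=a$, and that the $E_0$--coefficient of $Z_K$ is $1+a\gamma$. This coefficient equals $-(Z_K,E_0^*)$, so the Cauchy--Schwarz inequality gives $\kappa\geq a\gamma^2$.

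On a leg of determinant $a_i$ one has $\sum(e_v-1)\le a_i-1$, by induction on its length. Also $e_0\le n$. Hence $N\le2\sum a_i\le2na_n$. Theorem \ref{th:intro}(b) therefore applies whenever
$$a_1\cdots a_{n-1}\,\gamma^2\geq3000\,n .$$
For $n=3$ and $a_1\geq100$, the left side is at least $10100\cdot(0.97)^2>9000$. This proves Corollary \ref{cor:intro}(a). In general $\gamma\geq1/2-2/a_2$ for $n=3$, and $\gamma>4/5$ for $n\geq4$. Since $a_1\cdots a_{n-1}\geq2^{n-1}$, part (b) follows as well.

\begin{example}
Take a rational $(-1)$--curve which meets five disjoint rational curves, with self--intersections $-2$, $-3$, $-7$, $-43$ and $-1807$. The link is $\Sigma(2,3,7,43,1807)$. Here $N=1863$, $a=3263442$ and $\gamma>2$, so $\kappa>4a>1500N$. This graph with six vertices thus carries both a complete intersection and a non--smoothable Gorenstein singularity.
\end{example}

\subsection{Graphs with a given number of vertices}
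Let $\bar E_v$ be the curves of the minimal resolution, and $k_v=K\cdot\bar E_v\geq0$. The inverse of $(-(\bar E_v,\bar E_w))$ has positive entries in $\frac1\Delta\Z$. By (\ref{eq:ZK0}) this gives $\kappa\geq(\sum k_v)^2/\Delta$.

Let $m$ run over the multiplicities of $\bar E_v$ at the centres blown up to reach $\tX$. There are at most $s$ centres, and
$$k_v+2=-\bar E_v^2+2g_v+\sum m(m-1),\qquad e_v=-\bar E_v^2+\sum m^2 .$$
Since $m^2\le2m(m-1)+1$, we get $e_v+g_v\le2k_v+4+s$. The remaining curves of $\tX$ are rational and have $e_v\le s$. Hence
$$N\le2\sqrt{\Delta\kappa}+s(s+4).$$
For fixed $s$ and $\Delta$, the inequality $\kappa<10^6N$ therefore bounds $N$, and it holds for only finitely many graphs. So all but finitely many graphs with given $s$ and $\Delta$ carry a non--smoothable singularity. The case $\Delta=1$ gives Corollary \ref{cor:intro}(c).

\subsection{The size of the bounds}\label{ss:sharp}
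The graph with one rational vertex of weight $-e$ has $N=e$ and $\kappa=(e-2)^2/e$. It is rational, so it forces smoothability. The graph of $\Sigma(2,3,6k+1)$ has $N=2k+11$ and $\kappa=k+3$. It is elliptic, and its fundamental cycle has square $-1$. By \cite{Ne} every Gorenstein structure on it is a double point, hence smoothable. So both parts of Theorem \ref{th:intro} require a bound which is at least linear in $N$.

The criterion (\ref{eq:crit}) itself can be sharp. For simple elliptic singularities of degree $d$ we have $p_g=1$, $\iota=r=0$ and $\kappa=N-s=d$. The criterion reads $d\geq10$, which is Pinkham's bound \cite{Pi}.

\end{document}
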